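\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cS}{\mathcal S}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\CZ}{CZ}
\DeclareMathOperator{\lk}{lk}

\begin{document}
\title{Finite surgeries on three-bridge knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine every Dehn surgery with finite fundamental group on a hyperbolic knot of bridge number three or, more generally, of trunk at most six. Apart from the $(-2,3,7)$ and $(-2,3,9)$ pretzel knots, one infinite family of twisted torus knots occurs. The main step is to show that a hyperbolic L-space knot in this class is a closed $3$-braid. We find the braid axis among the periodic orbits of the monodromy, by filling the level spheres of a height function with holomorphic discs.
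\end{abstract}

\maketitle

Mattman~\cite{mat} and Futer, Ishikawa, Kabaya, Mattman, and Shimokawa~\cite{fikms} classified the non-trivial Dehn surgeries on hyperbolic $(p,q,r)$ pretzel knots that are \emph{finite}, meaning that the resulting manifold has finite fundamental group. Up to mirror image, they are
\begin{itemize}
\item slopes $17$, $18$, and $19$ on $(-2,3,7)$, and
\item slopes $22$ and $23$ on $(-2,3,9)$.
\end{itemize}
Hyperbolic $(p,q,r)$ pretzel knots have bridge number at most three. We extend the classification to all hyperbolic knots with that property, and somewhat further.

A knot has \emph{trunk} at most six if it meets each level sphere of some height function on $S^3$ in at most six points. This holds for every three-bridge knot and every Montesinos knot. For $a\ge0$ and $b\ge1$, let $K(a,b)$ be the closure of the $3$-braid
$$(\sigma_1\sigma_2)^{3b}\sigma_1^{2a+1}\sigma_2 .$$
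It is the torus knot $T(3,3b+1)$ with $a$ full twists added on two strands. It is a torus knot for $a\le 1$ and is hyperbolic for $a\ge2$. The knot $K(a,1)$ is the $(-2,3,2a+3)$ pretzel knot.

\begin{thm}\label{thmmain}
Let $K$ be a hyperbolic knot of trunk at most six. A non-trivial slope $s$ on $K$ is finite if and only if, up to mirror image,
\begin{itemize}
\item $K=K(2,b)$ with $b\ge1$, and $s=9b+9$;
\item $K=K(2,1)=(-2,3,7)$, and $s=17$ or $19$;
\item $K=K(3,1)=(-2,3,9)$, and $s=22$ or $23$;
\item $K=K(2,2)$ and $s=28$; or
\item $K=K(2,3)$ and $s=37$.
\end{itemize}
\end{thm}

A knot with a non-trivial finite surgery is an L-space knot~\cite{os2}, and most of our work goes into the following.

\begin{thm}\label{thmL}
A hyperbolic L-space knot of trunk at most six is, up to mirror image, $K(a,b)$ for some $a\ge2$ and $b\ge1$. The L-space knots of bridge number three are exactly the knots $K(a,b)$ with $a\ge0$, $b\ge1$, and their mirror images.
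\end{thm}

The knots $(-2,p,q)$ with $5\le p\le q$ treated in~\cite{fikms} have Alexander polynomial $1-t+t^3-2t^4+\cdots$, so they are not among the $K(a,b)$.

To prove Theorem~\ref{thmL}, we realise the suspension of the monodromy of $K$ as a Reeb flow and fill the level spheres with holomorphic discs. The boundary of each disc links $K$ at most three times. On stretching the neck, the discs converge to a curve asymptotic to a periodic orbit of period at most three. Either this curve is a page of an open book, which displays $K$ as a $3$-braid, or it degenerates and produces an essential Conway sphere. Lidman, Moore, and Zibrowius~\cite{lmz} showed that L-space knots have no such spheres.

We remark on earlier work. Ichihara and Jong~\cite{ij} classified finite surgeries on Montesinos knots. L-space knots were classified among pretzel knots by Lidman and Moore~\cite{lm}, among Montesinos knots by Baker and Moore~\cite{bm}, and among closed $3$-braids by Lee and Vafaee~\cite{lv}. Our proof uses the last of these. Schmalian and Sivek~\cite{ss} have recently determined the hyperbolic knots of genus at most five with lens space surgeries. Krishna and Morton~\cite{km} conjectured that the bridge and braid indices of a hyperbolic L-space knot agree. Theorem~\ref{thmL} proves this for bridge index three. We do not settle it for larger bridge index, where meridional spheres with six or more punctures would have to be excluded.

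Filling by discs and bubbling off planes are methods of Eliashberg~\cite{el} and Hofer~\cite{ho}. Geiges and Zehmisch~\cite{gz} apply them to a sweep-out of $S^3$. The way in which our curves form open books, or break, is modelled on the finite energy foliations of Hofer, Wysocki, and Zehnder~\cite{hwz3}.

Section~\ref{seclem} sets up the Reeb flow and gathers the facts we need about holomorphic curves. In Section~\ref{secsweep} the bound on the trunk yields a curve of index two. Section~\ref{secconway} rules out the one way in which that curve could break, and Section~\ref{secL} deduces Theorem~\ref{thmL}. In Section~\ref{secfinite} we find the finite surgeries on the knots $K(a,b)$, which completes the proof of Theorem~\ref{thmmain}.

\section{Lemmas}\label{seclem}

Until the end of Section~\ref{secL}, $K$ is a hyperbolic knot with a positive L-space surgery. We will use the following known properties.

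\begin{lemma}\label{lemknown}
\begin{enumerate}
\item $K$ is fibred, its open book supports the tight contact structure on $S^3$, and $K$ is not slice~\cite{gh,ni1,he}.
\item The pseudo-Anosov monodromy $\phi$ has no fixed point in the interior of the fibre~\cite{ni2}. In particular, $\Delta_K(t)=1-t+\cdots$.
\item The fractional Dehn twist coefficient is $1/n$ for an integer $n\ge2$~\cite{hkm,kr}.
\item Every sphere meeting $K$ transversely in four points is compressible in the knot exterior~\cite{lmz}.
\end{enumerate}
\end{lemma}

\subsection{A contact form}

Let $\lambda$ be a contact form on $S^3$ with Reeb field $X$. We write $\CZ$ for the Conley--Zehnder index in a global trivialisation of $\ker\lambda$. Given a simple closed orbit $L$, the \emph{degree} of a closed orbit $\gamma$ disjoint from $L$ is $\deg\gamma=\lk(\gamma,L)$. Let $M$ be the compact manifold obtained by blowing up $L$ to a torus. The flow extends to $M$. Call $L$ \emph{good} if the following hold.
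\begin{enumerate}
\item[(A1)] $L$ is isotopic to $K$ and is the binding of an open book $\theta\colon M\to\R/\Z$ with $d\theta(X)>0$ on all of $M$. The rotation number of $L$ in the Seifert framing exceeds $3/2$.
\item[(A2)] No closed orbit has degree one.
\item[(A3)] If $\gamma$ has degree two or three and is not isotopic to $K$, then every closed orbit freely homotopic to $\gamma$ in $S^3\setminus L$ has the same index as $\gamma$.
\end{enumerate}

\begin{lemma}\label{lemform}
There is a tight contact form $\lambda_0$ on $S^3$ and a solid torus $V=D^2\times S^1$ whose fibres $\{w\}\times S^1$ are Reeb orbits isotopic to $K$, with the following property. For any finite set of interior fibres, there is a nondegenerate contact form $\lambda$ with $\ker\lambda=\ker\lambda_0$ for which each of these fibres is a good orbit.
\end{lemma}

\begin{proof}
We smooth $\phi$ as in Cotton-Clay~\cite{cc} and then follow Colin and Honda~\cite{ch}.

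Collapse the boundary of the fibre to a point $o$, which we count as singular. Near a $k$-pronged singular point, use flat polar coordinates $(r,\vartheta)$ with the total angle rescaled to $2\pi$. The invariant area form is smooth in these coordinates. Along a singular orbit we choose them so that $\phi$ is the identity at every step but one. At that step it is a rotation $\rho$ composed with the time-one map of a Hamiltonian $cr^2\cos k\vartheta$.

Replace this Hamiltonian by $G(r)\cos k\vartheta$, where $G=cr^2$ outside a small disc, $G=0$ on a smaller disc $D$, and $G'>0$ outside $D$. The new flow commutes with $\rho$ and has no rest points or closed orbits outside $D$. So the periodic points that remain near the singular point lie in $D$, where the return map is $\rho$. At $o$, the rotation $\rho$ has order $n$. At a singular orbit where $\rho$ is trivial, take instead $G=r^k$ near the origin and add a small cut-off linear function. This gives $k-1$ nondegenerate saddles and no closed orbits.

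Let $\psi$ be the resulting area-preserving diffeomorphism. If the discs are small, $o$ is its only fixed point. Outside the disc $D$ about $o$, its orbits of period two or three are nondegenerate. They consist of one orbit for each such orbit of $\phi$, except that an unrotated singular orbit is replaced by $k-1$ parallel saddles of equal index. Distinct periodic orbits of $\phi$ are neither freely homotopic nor peripheral in the knot exterior~\cite{jg}.

Remove a still smaller disc about $o$ to get a surface $F$. Since $\Delta_K(1)=\pm1$, the map $\psi^*-1$ is invertible on $H^1(F)=H^1(F,\partial F)$. So the area form has a primitive $\beta$, rotation invariant near $\partial F$, such that $\psi^*\beta-\beta$ is the differential of a function vanishing near $\partial F$. Then $\lambda_0=dt+\beta$ is a contact form on a mapping torus of $\psi$, with return time equal to a large constant $C$ near the boundary.

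Near the boundary all orbits are closed and have slope $n$. With $\tau\in\R/\Z$ along these orbits and $\chi\in\R/\Z$ along the meridian,
$$\lambda_0=nC\,d\tau+A\,d\chi,\qquad \theta=n\tau+\chi .$$
Here $A$ is a positive function of the distance to the boundary. It decreases towards the boundary because the twist coefficient is positive. Letting $A$ continue down to zero extends $\lambda_0$ over $S^3$ and produces $V$. The form is supported by the open book of $K$, so it is tight.

The core of $V$ is good for $\lambda_0$, with rotation number $n$. Any other interior fibre is the image of the core under a diffeomorphism that is supported in $V$ and preserves the oriented orbits. So it is good as well. Choose a nondegenerate $\lambda$, with the same kernel and $C^\infty$-close to $\lambda_0$, that keeps the given fibres as orbits. Condition (A1) is open. An orbit of degree at most three has bounded period. It is therefore either the continuation of one of the nondegenerate orbits above, or a peripheral orbit $C^1$-close to a parallel copy of $K$. This gives (A2) and (A3).
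\end{proof}

\subsection{Holomorphic curves}

Fix a nondegenerate $\lambda$ with a good orbit $L$. Let $W$ be a star-shaped ball bounded by $(S^3,\lambda)$ and $\widehat W$ its completion. Let $W_R$ be the ball obtained from $W$ by attaching a neck $[-R,0]\times S^3$. Choose a generic cylindrical almost complex structure $J$ on $\R\times S^3$ and extend it generically over $W$. On $W_R$ we allow a small fixed perturbation of $J$ in the collar $[-1,0]\times S^3$, away from $[-1,0]\times L$. All curves have finite energy.

A plane asymptotic to $\alpha$ has index $\CZ(\alpha)-1$. A cylinder from $\alpha$ down to $\gamma$ has index $\CZ(\alpha)-\CZ(\gamma)$. A curve with an end at a simple orbit is somewhere injective, hence regular~\cite{dr}. Its index is at least zero in $\widehat W$, and at least one in $\R\times S^3$ unless it is a trivial cylinder.

Call a closed orbit \emph{short} if it is simple, has degree two or three, and is a slice knot. A short orbit is not isotopic to $K$, so (A3) applies to it.

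\begin{lemma}\label{lemchain}
Suppose a sequence of embedded holomorphic curves of one of the following kinds converges to a building, in the sense of~\cite{behwz}:
\begin{enumerate}
\item planes in $\R\times S^3$ or in $\widehat W$ asymptotic to a short orbit;
\item cylinders in $\R\times S^3$ between two short orbits;
\item discs in $W_R$, with $R\to\infty$, whose boundaries lie in $\partial W_R\setminus L$ and have linking number at most three with $L$, and which do not bubble at the boundary.
\end{enumerate}
Then each level is a single curve with at most one negative end, and all breaking orbits are short. The degree drops strictly along every non-trivial cylinder in $\R\times S^3$.
\end{lemma}

\begin{proof}
The building is a tree of genus zero curves. By Stokes' theorem each curve has a positive end or a boundary, and so it has exactly one. We work downwards from the top.

Let $v$ be a non-trivial curve with a short positive end, or the top curve in case (3). Take a circle near each negative end of $v$. By positivity of intersections with $\R\times L$, the linking numbers of these circles with $L$ sum to at most three. By (A2), an end at an orbit disjoint from $L$ contributes at least two, and at least four if the orbit is multiply covered. An end at the $k$-fold cover of $L$ winds at least $k$ times the rotation number of $L$~\cite{hwz1}. So it contributes more than $3k/2$, and the same bounds hold. Hence $v$ has at most one negative end, at a simple orbit $\gamma$.

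The approximating curves contain level circles that are $C^1$-close to $\gamma$. By the maximum principle, the part of the curve beyond such a circle lies below its level. That part is an embedded disc or, in case (2), a concordance to a slice knot. So $\gamma$ is slice. In particular $\gamma\ne L$, and $\gamma$ is short.

Finally, a cylinder between short orbits of equal degree misses $\R\times L$. Its ends are then freely homotopic in $S^3\setminus L$, so its index is zero by (A3), and it is trivial.
\end{proof}

The next lemma is standard intersection theory.

\begin{lemma}\label{lemnice}
Let $u$ be an embedded plane or cylinder in $\R\times S^3$ with ends at distinct short orbits. Suppose that either $u$ is a plane of index one, or $u$ has index two and its orbits have odd index.
\begin{enumerate}
\item The projection of $u$ to $S^3$ is an embedding, transverse to $X$, that misses the asymptotic orbits.
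\item Every plane or cylinder with the same ends, in $\R\times S^3$ or $\widehat W$, is embedded. In $\R\times S^3$, it is a translate of $u$ or its projection is disjoint from that of $u$.
\item In index one, two such planes that are not translates approach their orbit from opposite directions.
\item In index two, the projections of nearby curves foliate a neighbourhood of the projection of $u$. If the component of $u$ in the moduli space is compact modulo translation, its projections are the pages of an open book whose binding consists of the asymptotic orbits.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the normal Chern number is zero. As the ends are distinct and simple, the adjunction formula shows that Siefring's self-intersection number of $u$ is zero. Since $H_2(S^3)=H_2(W)=0$, intersection numbers and singularity counts depend only on the ends. The assertions now follow from~\cite{hwz1} and~\cite[Section~2]{si}. For the open book, see also~\cite{hwz2}.
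\end{proof}

\section{Sweeping out by holomorphic discs}\label{secsweep}

In this section we assume that $K$ has trunk at most six, and prove

\begin{prop}\label{propcurve}
For some nondegenerate $\lambda$ with a good orbit $L$, there is an embedded curve $P$ of index two in $\R\times S^3$ whose positive end is at a short orbit $\alpha$ with $\CZ(\alpha)=3$. Either $P$ is a plane, or it is a cylinder down to a short orbit $\gamma$ with $\CZ(\gamma)=1$, $\deg\alpha=3$, and $\deg\gamma=2$.
\end{prop}

\subsection{Standard spheres}

Let $\xi=\ker\lambda_0$. Choose a height function $f$ with minimum $p_-$, maximum $p_+$, and levels $S_t$, so that the core of $V$ is in general position and meets each level in at most six points. The same bound holds for nearby fibres. We may assume that, near $p_\pm$, the levels are round spheres in Darboux balls that miss these fibres.

Call a sphere \emph{standard} if its characteristic foliation has just two singular points, a nondegenerate source and a nondegenerate sink. These are its \emph{poles}. A \emph{slab} is a smooth one-parameter family of disjoint standard spheres separating $p_-$ from $p_+$, together with a fibre of $V$ that meets each sphere transversely in at most six points. A slab \emph{straddles} $t$ if $S_t$ lies strictly between two of its spheres. The round spheres of radius in $(0,\delta]$ about $p_-$ and $p_+$ form two \emph{end slabs}. All other slabs will be parametrised by compact intervals.

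\begin{lemma}\label{lemslab}
For a suitable $f$, there are finitely many slabs, including the end slabs, such that each regular value is straddled by one of them.
\end{lemma}

\begin{proof}
We first make the levels convex, using Giroux's proof of the uniqueness of the tight structure on $S^3$~\cite[Section~2.H]{gi} (see also \cite[Chapter~3]{mas} and \cite[Lemma~2.23]{vo}). After a $C^\infty$-small perturbation, all but finitely many levels are convex. Each exceptional level has one retrograde saddle connection. The connection is removed by eliminating the singular points of a tree in that level, through an isotopy supported in an arbitrarily small neighbourhood of the tree. A generic fibre misses these finitely many trees. So we may assume that every level is convex, and that there is an open set of fibres each meeting every level in at most six points.

Fix $t$. A transverse contact vector field gives a collar of $S_t$ in which $\xi=\ker(\beta+v\,dz)$, where $\beta$ and $v$ do not depend on the collar coordinate $z$. By tightness, $\{v>0\}$ is a disc. On it $\beta_+=\beta/v$ is a Liouville form, and the graph of a function $g$ has characteristic foliation $\ker(\beta_++dg)$.

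Choose a closed disc $D\subset\{v>0\}$ that contains the zeros of $\beta_+$ and has the Liouville field pointing out along $\partial D$. By Moser's theorem, there is a function $g_0$ supported in the interior of $D$ such that $\beta_++dg_0$ is conjugate on $D$ to the radial form on a round disc. Let $\varphi_s$ be the Liouville flow. For $s\ge0$ put $D_s=\varphi_{-s}(D)$ and $g_s=e^{-s}g_0\circ\varphi_s$. On $D_s$ we have
$$\beta_++dg_s=e^{-s}\varphi_s^*(\beta_++dg_0).$$
So this form has a single zero, which is a nondegenerate source. As $s\to\infty$, the function $g_s$ tends to zero uniformly, and $D_s$ shrinks to a compact set of area zero. The same argument applies to $\{v<0\}$. We obtain a compact null set $Z\subset S_t$ and arbitrarily $C^0$-small functions $g$, supported arbitrarily near $Z$, whose graphs are standard.

By Sard's theorem, some fibre $L_t$ in our open set is transverse to $S_t$ and misses $Z$. Choose a neighbourhood $U$ of $Z$ and $\delta>0$ so that $L_t$ misses $U\times[-2\delta,2\delta]$ and meets each $S_t\times\{z\}$, $|z|\le2\delta$, transversely in at most six points. Take $g$ supported in $U$ with $|g|<\delta$. The graphs of $g+\tau$, for $|\tau|\le\delta$, form a slab with fibre $L_t$ that straddles $t$. Straddling is an open condition, so finitely many slabs suffice.
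\end{proof}

Now apply Lemma~\ref{lemform} to the fibres of these slabs to fix $\lambda$. We perturb $J$ in the collar of $W_R$ generically, away from these fibres, keeping $\partial W_R$ strictly $J$-convex.

\subsection{Filling the spheres}

We use the theorem on filling by holomorphic discs in the following form~\cite{el,ye,gs}.

\begin{thm}\label{thmfill}
Let $\Sigma\subset\partial W_R$ be a standard sphere. The complement of its poles is foliated by circles, transverse to the characteristic foliation, that bound pairwise disjoint embedded holomorphic discs of index one. The discs shrink to the poles at the two ends of the family, and together with the poles they form an embedded $3$-ball $B(\Sigma)$.
\end{thm}

The family of discs is unique and automatically regular, so $B(\Sigma)$ varies continuously with $\Sigma$; compare~\cite{ho,gz}.

\begin{lemma}\label{lemcover}
Every interior point $x$ of $W_R$ lies on $B(\Sigma)$ for some sphere $\Sigma$ in one of the slabs.
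\end{lemma}

\begin{proof}
Each $B(\Sigma)$ cuts $W_R$ into two parts, one containing $p_+$ and the other $p_-$. Suppose $x$ lies on none of the fillings. By continuity, $x$ is on the same side of all fillings from a given slab. Call the slab \emph{low} if this is the side of $p_+$, and \emph{high} otherwise. Fillings of small round spheres are small, by the monotonicity lemma. So the end slab at $p_-$ is low and the end slab at $p_+$ is high.

By connectedness, some $t$ is straddled by both a low slab and a high slab. Take $\Sigma$ from the low slab lying above $S_t$, and $\Sigma'$ from the high slab lying below $S_t$. Circles on disjoint spheres have linking number zero, so positivity of intersections shows that $B(\Sigma)$ and $B(\Sigma')$ are disjoint. The $p_+$ side of $B(\Sigma)$ is then contained in the $p_+$ side of $B(\Sigma')$. But $x$ lies in the first and not in the second, a contradiction.
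\end{proof}

\begin{proof}[Proof of Proposition~\ref{propcurve}]
There are countably many closed orbits and, up to translation, countably many somewhere injective curves of index one in $\R\times S^3$. Choose a point $y\in S^3$ that lies on none of these orbits and on none of the projections of these curves.

By Lemma~\ref{lemcover}, for each $R$ a disc from one of the slabs passes through $(-R/2,y)$. Along a sequence $R\to\infty$ the slab is constant. Let $L$ be its fibre. Only finitely many discs in each filling have boundary meeting $L$. So we can find a disc $u_R$ that passes within $1/R$ of $(-R/2,y)$ and whose boundary misses $L$. The sphere containing $\partial u_R$ meets $L$ in at most three points of each sign. Hence
$$\lk(\partial u_R,L)\le3 .$$

The small discs near the poles lie in the collar, where $J$ does not depend on $R$. So the circles $\partial u_R$ avoid a fixed neighbourhood of the poles. For the same reason, in an end slab the radii of the spheres are bounded below. The energy of $u_R$ is bounded in terms of the integral of $|d\lambda|$ over the sphere. There is no bubbling at the boundary, because the boundary of any non-constant disc, punctured or not, winds positively around the poles, and $\partial u_R$ winds only once~\cite{ho,gz}. Thus a subsequence converges to a building~\cite{behwz,ab}, and Lemma~\ref{lemchain} applies.

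The top level is a disc $v$ with one negative end, at a short orbit $\alpha$. It is injective near its boundary, and the boundary condition moves in a one-parameter family. By genericity of $J$ in the collar, $v$ has index at least $-1$. The whole building has index one, so the levels below $v$ have total index $\CZ(\alpha)-1\le2$.

One of these levels is a curve $P$ in $\R\times S^3$ that meets $\R\times\{y\}$. By the choice of $y$, it has index at least two. So $\CZ(\alpha)=3$, and $P$ is the only non-trivial level in $\R\times S^3$. Either $P$ is a plane, or it is a cylinder capped by a plane of index zero in $\widehat W$. In the second case, the degrees are given by Lemma~\ref{lemchain}. Finally, $P$ is somewhere injective and is a limit of embedded curves, so it is embedded.
\end{proof}

\section{Planes of index one}\label{secconway}

In this section $\lambda$ is any nondegenerate tight contact form with a good orbit $L$. We prove

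\begin{prop}\label{propnoplane}
No embedded plane in $\R\times S^3$ is asymptotic to a short orbit of degree two and index two.
\end{prop}

Suppose that $Q$ is such a plane, asymptotic to $h$. Since $\CZ(h)$ is even, $h$ is positive hyperbolic. We will construct a Conway sphere and show that it is incompressible, contrary to Lemma~\ref{lemknown}(4).

\subsection{A Conway sphere}

The planes in $\widehat W$ asymptotic to $h$ are embedded, by Lemma~\ref{lemnice}(2), and they form a $1$-manifold. High translates of $Q$ make up one end of a component. A sequence tending to the other end converges to a building with a non-trivial level in $\R\times S^3$. The degree cannot drop below two, so by Lemma~\ref{lemchain} this level is a plane $Q'$. The planes in the sequence eventually lie in the cylindrical end of $\widehat W$. As $Q'$ is rigid up to translation, they are high translates of $Q'$. The two ends are distinct, so $Q'$ is not a translate of $Q$.

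From now on $Q$ and $Q'$ denote the projections to $S^3$. By Lemma~\ref{lemnice}, the union $\Sigma=Q\cup h\cup Q'$ is an embedded $C^1$ sphere, transverse to $X$ away from $h$. Each of the two discs meets $L$ in two points. When co-oriented by $X$, both discs have boundary $+h$. So if $B$ is either ball bounded by $\Sigma$, the flow enters $B$ through one disc and leaves through the other.

We enlarge $B$ slightly so that $h$ lies in its interior. Near $h$, choose transverse coordinates $(x,y)$ in which $\dot x$ is a positive multiple of $x$ and $\dot y$ is a negative multiple of $y$. The direction from which $Q$ approaches $h$ is an eigenvector of the asymptotic operator, with non-zero eigenvalue. The linearised flow therefore crosses this direction in one sense only. The direction has the same winding as the axes, so it never meets them.

We may thus assume that $B$ contains the positive half-axes. The flow then enters $B$ in the quadrant $x>0>y$ and leaves in the quadrant $x<0<y$. Add to $B$ the thin solid torus whose cross-section is the triangle bounded by $\Sigma$ and the lines $x=-\ve$ and $y=-\ve$. The flow enters through the side $y=-\ve$ and leaves through the side $x=-\ve$.

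Let $N\subset M$ be the enlarged ball, blown up along $L$. It is the exterior of the two-string tangle $(B,B\cap L)$. There is a compact twice-holed disc $E\subset\partial N$ such that a point of $N$ flows out of $N$ immediately if and only if it lies in $E$. Both strings end on $E$. Every closed orbit contained in $N$ lies in its interior, and $h$ is one of them.

\subsection{Counting closed orbits}

The following is a form of Fried's homological identities for closed orbits~\cite{fr1}. Normalise the flow so that $d\theta=1$ along it, and let $F$ be a generic page. Let $\Lambda=\Q[t^{\pm1}]$, with coefficients twisted by $\theta$.

\begin{lemma}\label{lemlef}
Let $r_i$ be the map induced on $H_i(F\cap N,F\cap E;\Q)$ by the time-one flow. Then $H_i(N,E;\Lambda)$ is the cokernel of $1-tr_i$. Moreover, $\sum(-1)^i\operatorname{tr}r_i^k$ is the sum of the fixed point indices of the time-$k$ map, over the points of $F$ on closed orbits in $N$ whose degree divides $k$. The same holds for any finite cover of $(N,E)$.
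\end{lemma}

\begin{proof}
Attach $E\times[0,\infty)$ to $N$, and continue the flow and $\theta$ along the second factor. Since $E$ is closed, the exit time from $N$ is continuous, and we obtain a semiflow. The enlarged pair is homotopy equivalent to the mapping torus of the time-one map on its page. The Wang sequence gives the first assertion. The time-one map induces a self-map of $(F\cap N)/(F\cap E)$ that is constant near the base point. The Lefschetz fixed point theorem gives the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propnoplane}]
By Lemma~\ref{lemknown}(4), we may choose $B$ to contain a compressing disc for $\Sigma\setminus L$. This disc separates the two strings. Since $K$ is prime, the tangle is either rational, or rational with a copy of $K$ tied into one string.

Let $N_0$ be the exterior of the underlying rational tangle. Its group is free on positive meridians $m_1$ and $m_2$. The disc $E$ is a neighbourhood of an arc joining ends of different strings. Straighten this arc on the pillowcase. As in the usual presentation of a two-bridge knot group, $\pi_1(E)$ is then generated by $m_1$ and $wm_2w^{-1}$, where
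$$w=m_2^{\pm1}m_1^{\pm1}\cdots m_2^{\pm1}m_1^{\pm1}$$
is a possibly empty word of even length $l$. Let $e_j$ be the exponent sum of its first $j$ letters. By Fox calculus, $H_1(N_0,E;\Lambda)$ has order
$$D(t)=\frac{\partial(wm_2w^{-1})}{\partial m_2}=\sum_{j=0}^{l}(-1)^jt^{e_j},$$
and the other homology groups vanish.

As $e_{j+1}=e_j\pm1$, no terms cancel and the exponents fill an interval. Normalised from either end, $D=1-\kappa t+\cdots$, where $\kappa\ge0$ and $\kappa=0$ only if $w$ is empty. Tying $K$ into a string multiplies the order by $\Delta_K=1-t+\cdots$.

If $w$ is non-empty or the local knot is present, it follows that $\det(1-tr_1)$ has a non-zero linear term, while the other $r_i$ are nilpotent. By Lemma~\ref{lemlef} there is a closed orbit of degree one, contradicting (A2).

Otherwise, the inclusion $E\to N$ is a homotopy equivalence and $\pi_1(N)$ is free. There are finitely many orbits of degree two in $N$. Let $g_1,\dots,g_k$ be those that are not conjugate to $h$ in $\pi_1(N)$. Free groups are conjugacy separable, so there is a finite quotient in which no $g_i$ is conjugate to $h$. Let $m$ be the order of $h$ in that quotient, and take the product with the degree modulo $2m$. In this product, no $g_i$ is conjugate to any power $h^j$. Indeed, comparing degrees would give $j\equiv1\pmod m$.

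Pass to the finite cover of $N$ given by the preimage of $\langle h\rangle$. It contains a lift of $h$, and all its orbits of degree two project to orbits freely homotopic to $h$. By (A3) these are positive hyperbolic, so each of their points has fixed point index $-1$. There are no orbits of degree one. Hence the Lefschetz number of the time-two map is negative. But the relative homology of the covering pair vanishes, so every $r_i$ is nilpotent and that number is zero. This contradiction proves the proposition.
\end{proof}

\section{Three-bridge L-space knots}\label{secL}

In this section we prove Theorem~\ref{thmL}.

\begin{proof}[Proof of Theorem~\ref{thmL}]
Suppose that $K$ is hyperbolic of trunk at most six. After taking a mirror image, it has a positive L-space surgery. Let $P$ be the curve of Proposition~\ref{propcurve}. By Lemma~\ref{lemnice}(2), all curves in its component of the moduli space are embedded.

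We claim that this component is compact modulo translation. If not, a sequence in it breaks into two levels of index one, joined along an orbit $h$ with $\CZ(h)=2$. By Lemma~\ref{lemchain}, $h$ is short and $\deg h<\deg\alpha$, so $\deg h=2$. If $P$ is a cylinder, the same lemma gives $\deg\gamma<2$, which is false. If $P$ is a plane, the lower level is an embedded plane asymptotic to $h$, contrary to Proposition~\ref{propnoplane}. This proves the claim.

By Lemma~\ref{lemnice}(4), we obtain an open book of $S^3$ whose pages are transverse to $X$, and hence to $L$. Suppose the pages are annuli. Then the binding $\alpha\cup\gamma$ is a Hopf link, and $L$ meets each page in $\deg\alpha-\deg\gamma=1$ point. Such a curve is isotopic into a Heegaard torus, which is impossible for a hyperbolic knot. So the pages are discs, and $L$ is a closed braid on $\deg\alpha\le3$ strands.

By Lee and Vafaee~\cite{lv}, in the normal form of~\cite[Corollary~4.4]{km}, an L-space knot of braid index three is $K(a,b)$ or its mirror image. Closed $2$-braids, $K(0,b)$, and $K(1,b)$ are torus knots. This proves the first assertion.

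For the second, L-space knots are prime~\cite{krc}, and prime satellite knots have bridge number at least four by Schubert's theorem. So a three-bridge L-space knot is hyperbolic or a torus knot $T(3,q)$, and in both cases it is on our list. Conversely, each $K(a,b)$ is an L-space knot~\cite{va}. It is not a two-bridge knot, since the only two-bridge L-space knots are the $T(2,q)$~\cite{os2}.
\end{proof}

\section{Finite surgeries on $K(a,b)$}\label{secfinite}

In this section, let $K=K(a,b)$ with $a\ge2$. By Theorem~\ref{thmL}, it remains to find the finite slopes of these knots. For $b=1$ they are the pretzel knots $(-2,3,2a+3)$. Their non-trivial finite slopes are the five listed at the start of the paper~\cite{mat}. So Theorem~\ref{thmmain} follows once we prove

\begin{thm}\label{thmKab}
Let $a,b\ge2$. A non-trivial slope $s$ on $K(a,b)$ is finite if and only if $a=2$ and either $s=9b+9$, or $b\in\{2,3\}$ and $s=9b+10$.
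\end{thm}

The genus of $K$ is $g=3b+a$. Define $\cS\subset\Z_{\ge0}$ by $\Delta_K(t)/(1-t)=\sum_{j\in\cS}t^j$. The Burau representation gives
$$\sum_{j\in\cS}t^j=\frac{1+t^{3b}(t^2-t^3+t^4-\dots+t^{2a})+t^{2g+2}}{1-t^3},$$
so that
\begin{equation}\label{eqS}
\cS\cap[0,3b+3]=\{0,3,6,\dots,3b,\ 3b+2\}.
\end{equation}
Thus $\cS$ is not a semigroup, and $K$ is not a torus knot. It is therefore hyperbolic~\cite[Lemma~4.2]{km}. The torsion coefficients of $K$ are
\begin{equation}\label{eqt}
t_i=\#\bigl(\cS\cap[0,g-i)\bigr)\qquad(i\ge0).
\end{equation}

\subsection{Three candidate slopes}

\begin{lemma}\label{lemcand}
A non-trivial finite slope of $K$ has the form $9b+4a+r$ with $r\in\{0,1,2\}$.
\end{lemma}

\begin{proof}
A non-integral finite slope is half-integral~\cite{bz}. In that case Li and Ni~\cite[Theorem~1.2]{ln} show that $K$ has the Alexander polynomial of $T(2,5)$ or of one of eight cable knots. For these knots the least positive element of $\cS$ is $2$, $4$, or $6$. This contradicts~\eqref{eqS}, so the slope is an integer.

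Our braid is conjugate to $(\sigma_1\sigma_2)^{3b+3}\sigma_1^{2a-3}\sigma_2^{-1}$. This is a pseudo-Anosov braid with exponent sum $e=6b+2a+2$ and fractional Dehn twist coefficient $b+1$. Realise it by a loop of quadratic differentials $u\,dz^2/\prod(z-z_i)$, whose horizontal foliations suspend to the invariant foliation. The single prong at infinity points in the direction of $u$, so $u$ makes $b+1$ turns. The single prong at $z_i$ points in the direction of $u^{-1}\prod_{j\ne i}(z_i-z_j)$. Together these three prongs make $e-3(b+1)$ turns. Adding the writhe, the degeneracy slope on $K$ is
$$2e-3(b+1)=9b+4a+1 .$$
On the braid axis, the degeneracy slope has distance $b+1\ge2$ from the meridian. So if $|s-(9b+4a+1)|\ge2$, the suspended lamination is essential in the surgered manifold, and the fundamental group is infinite~\cite{go}.
\end{proof}

\subsection{The slope $9b+4a+2$ and the cyclic slopes}

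Let $x,y,z$ be the Artin generators of the knot group. Put $c=xy$, $\alpha=cz$, and $T=\alpha^bc^a$. The Artin relations, any one of which is redundant, are
$$z=TxT^{-1},\qquad x=(Tc)\,y\,(Tc)^{-1},\qquad y=(z\alpha^b)\,z\,(z\alpha^b)^{-1}.$$
With $U=zT$, the first two eliminate $x$ and $y$ and give $T^2c=U^2$. So the knot group is $\langle T,U\mid T=\alpha^bc^a\rangle$, where
$$z=UT^{-1},\qquad c=T^{-2}U^2,\qquad \alpha=T^{-2}U^3T^{-1}.$$
The product of the three conjugating words is the peripheral element
$$\ell=T^2\alpha^{b+1}=U^3c^{-a}.$$
Its linking number with $K$ is $9b+4a+3$, and this is its slope. Surgery of slope $9b+4a+r$ adds the relation $\ell=z^{3-r}$. Since $U^3=zT^3c$, the resulting group is
\begin{equation}\label{eqpi}
\pi_r=\langle T,U\mid c^{a-1}=z^{r-2}T^3,\ \ \alpha^{b+1}=T^{-2}z^{3-r}\rangle .
\end{equation}

\begin{lemma}\label{lemr2}
Let $a,b\ge2$. The group $\pi_2$ is finite if and only if $a=2$ and $b\le3$. If $a=2$, then $\pi_1$ is cyclic.
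\end{lemma}

\begin{proof}
Put $d=T^{-1}\alpha T=T^{-3}U^3$. For $r=2$, the relations in~\eqref{eqpi} become $T^3=c^{a-1}$ and $U^2=d^{-b}$. So $\pi_2$ is obtained from the groups
$$\langle T,c\mid T^3=c^{a-1}\rangle\quad\text{and}\quad\langle U,d\mid U^2=d^{-b}\rangle$$
by setting $T^3=U^3d^{-1}$ and $T^2c=U^2$.

Suppose $a\ge3$. In each factor, one of the two identified elements is central of infinite order. The other has infinite order modulo the centre. So $\pi_2$ is an amalgam over $\Z^2$, and is infinite.

If $a=2$, then $c=T^3$, and $U^2=T^5$ is central. The quotient by this element is the $(2,5,b)$ triangle group. As $\pi_2$ has finite abelianisation, it is finite exactly when the quotient is, that is, when $b\le3$.

Now let $a=2$ and $r=1$, so that $c=z^{-1}T^3$. With $v=zT^{-2}$, the identity $T^2c=(zT)^2$ becomes $T^3=v^{-3}$. Hence $T^3$ is central and $\alpha=T^3$. The second relation gives $T=z^{-2}T^{3b+6}$. The group is then generated by $z$ and a central element, so it equals its cyclic abelianisation.
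\end{proof}

\subsection{The slopes $9b+4a$ and $9b+4a+1$}

Let $a,b\ge2$ and $p=9b+4a+r=4g-3b+r$, with $r\in\{0,1\}$. Suppose that $p$-surgery gives a manifold $Y$ with finite fundamental group. By geometrisation, $Y$ is spherical. Its correction terms are~\cite{os1}
$$d(Y,\pm i)=\frac{(p-2i)^2-p}{4p}-2t_i\qquad(0\le i\le p/2).$$

\begin{lemma}\label{lemprism}
$Y$ is not a prism manifold.
\end{lemma}

\begin{proof}
If it is, then $4$ divides $p$ and $Y$ contains a Klein bottle. By~\cite{nw} or \cite[Theorem~A]{lrs}, we have $|d(Y,i)-d(Y,i+p/2)|\le1$ for all $i$. Taking $i=p/4-j$ gives
$$|j-2(t_{p/4-j}-t_{p/4+j})|\le1\qquad(0\le j\le p/4).$$
Put $m=g-p/4=(3b-r)/4$, which is an integer. By~\eqref{eqt}, the interval $[m-j,m+j)$ contains exactly $j/2$ elements of $\cS$ for $j=2,4,6$.

The possible values of $m$ are $2$, $3$, and integers $m\ge5$. By~\eqref{eqS}, if $m=2$ the interval with $j=2$ contains two elements. If $m=3$, the interval with $j=4$ contains three. If $m\ge5$, the interval with $j=6$ contains four. Each case is a contradiction.
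\end{proof}

\begin{lemma}\label{lemlattice}
We have $r=1$ and $a=2$.
\end{lemma}

\begin{proof}
Up to orientation, $Y$ bounds a negative definite plumbing on a linear or three-legged tree with weights at most $-2$. In the three-legged case, Lemma~\ref{lemprism} shows that the base orbifold is $(2,3,3)$, $(2,3,4)$, or $(2,3,5)$. If the central weight is $-2$, then $|H_1(Y)|$ is at most $15$, $22$, or $29$, respectively, and in the last case it is prime to $30$. But $p$ is $26$, $27$, or at least $30$. So the central weight is at most $-3$.

In all cases, then, $Y$ is the double branched cover of an alternating link. Hence it bounds a sharp $4$-manifold~\cite{os3}. Up to sign, the intersection form is the lattice $\Lambda$ of integer flows on a graph with no loops. Greene's changemaker theorem~\cite{gr} (see also \cite[Section~2]{mc}) now says that $\Lambda\cong\sigma^\perp\subset\Z^N$, where $\sigma$ has the following properties. Its entries are positive, and at least one equals $1$. They satisfy $\sum\sigma_i^2=p$ and $\sum\sigma_i(\sigma_i-1)=2g$. Finally, for $0\le i\le p/2$,
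$$8t_i\le|w|^2-N$$
whenever $w$ has odd entries and $w\cdot\sigma\equiv p+2i\pmod{2p}$.

Suppose that $k$ entries of $\sigma$ have sum $m\le g$. Take $w$ equal to $-3$ in those places and $-1$ elsewhere. This gives $t_{g-m}\le k$, so $\cS\cap[0,m)$ has at most $k$ elements. Every entry of $\sigma$ is at most $g$, because $g\ge8$. The case $k=1$ and~\eqref{eqS} show that every entry is at most $3$.

Let $b'$, $a'$, and $r'\ge1$ count the entries equal to $3$, $2$, and $1$. Then $g=3b'+a'$ and $p=4g-3b'+r'$. The case $k=b+1$ and~\eqref{eqS} show that $b'\le b$. Since $r=r'+3(b-b')$ and $r\le1$, we conclude that $r=r'=1$, $b'=b$, and $a'=a$.

Suppose $a\ge3$. Let $e,f_1,f_2,f_3,h$ be basis vectors of $\Z^N$ on which $\sigma$ takes the values $1,2,2,2,3$. Then $\Lambda$ contains
$$u=f_1-f_2,\quad w_1=f_2-f_3,\quad w_2=h-f_1-e,\quad w_3=f_2+f_3-e-h,$$
and $u\cdot w_i=-1$ for each $i$. These vectors have norm at most four and the graph has no loops. So, as flows, they take values in $\{0,\pm1\}$. The flow $u$ is supported on two edges, and each $w_i$ is opposite to $u$ on one of them. Two of the $w_i$ must use the same edge, and their sum $v$ has value $\pm2$ there.

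Let $y$ be a simple cycle through that edge that follows the direction of $v$. Then $y\cdot(v-y)\ge1$, so $v-2y\in\Lambda$ has norm at most $|v|^2-4$. Its entries in $\Z^N$ have the same parities as those of $v$. There are three cases.
\begin{itemize}
\item If $v=w_1+w_2$, then $|v|^2=5$ and $v$ has five odd entries. This is impossible.
\item If $v=w_1+w_3=2f_2-e-h$, then $v-2y=\pm e\pm h$.
\item If $v=w_2+w_3=f_2+f_3-f_1-2e$, then $v-2y=\pm f_1\pm f_2\pm f_3$.
\end{itemize}
In the last two cases $v-2y$ is not orthogonal to $\sigma$. Therefore $a=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmKab}]
By Lemma~\ref{lemcand}, a non-trivial finite slope is $9b+4a+r$ with $r\in\{0,1,2\}$. For $r\le1$, Lemma~\ref{lemlattice} leaves only the slope $9b+9$ on $K(2,b)$, and this slope is cyclic by Lemma~\ref{lemr2}. For $r=2$, Lemma~\ref{lemr2} gives exactly the slope $28$ on $K(2,2)$ and the slope $37$ on $K(2,3)$.
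\end{proof}

\end{document}
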